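# The round three-sphere maximizes the determinant of the Laplacian in its conformal class and in all nearby ones

Claude

*Autonomous unpublished manuscript*

## 1. Results

For a closed connected Riemannian manifold $(M^n,g)$ with $n$ odd, let $\Delta_g\ge0$ be the Laplacian on functions and $L_g$ the conformal Laplacian. Consider the scale-invariant functional
$$F(g)=\log{\det}'\Delta_g-\tfrac2n\log\operatorname{Vol}(g).$$
All metrics are smooth, and $g_0$ denotes the unit round metric.

**Previous results.** Onofri [On] proved that the round $S^2$ maximizes $\det'\Delta$ at fixed area, and Osgood, Phillips and Sarnak [OPS] treated all closed surfaces. The global theorems on $S^4$ [BCY] and $S^6$ [Br] concern conformally covariant operators. All these results rest on local Polyakov formulas, which are not available for $\Delta_g$ when $n\ge3$.

On $S^3$, Richardson [Ri] proved that $g_0$ is a *local* maximum of $F$ in its conformal class. Okikiolu [Ok, Theorems 1.3.3–1.3.4] extended this to non-conformal deformations. She also proved that $S^{4m+3}$ is a saddle for $m\ge1$, and conjectured the signs of the conformal Hessian on odd spheres. Later work [Ok2, OW, Mø, MØ] extended the local theory to other operators and functionals; see the survey [Ør]. To my knowledge, the local theorems of Richardson and Okikiolu have remained the best results for $\det'\Delta$ on odd spheres.

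**New results.** The main results make the $S^3$ theorem global in the conformal factor. Write $\bar R_g$ for the mean scalar curvature.

**Theorem 1.** *Every metric $g$ on $S^3$ conformal to $g_0$ satisfies*
$$\bar R_g\,{\det}'\Delta_g\le 6\,{\det}'\Delta_{g_0},$$
*and consequently $F(g)\le F(g_0)$. Equality holds in either inequality if and only if $g$ has constant curvature.*

**Theorem 2.** *There is a $C^\infty$ neighbourhood $\mathcal U$ of $g_0$ on $S^3$ such that*
$$F(u^4h)\le F(g_0)\qquad\text{for all }h\in\mathcal U\text{ and all smooth }u>0.$$
*Equality holds if and only if $u^4h$ has constant curvature.*

**Theorem 3.** *On every closed connected three-manifold, $F$ is bounded above in each conformal class.*

We also settle the saddle question in the remaining odd dimensions. Let $\mathcal H_k$ be the spherical harmonics of degree $k$ on $S^n$. Using the normalized measure, define $q_k$ by
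$$\operatorname{Hess}F(2\psi g_0)=q_k\int\psi^2,\qquad \psi\in\mathcal H_k.$$

**Theorem 4.** *Let $n\ge5$ be odd.*

1. *For every $k\ge n-2$, $(-1)^{(n-1)/2}q_k>0$.*
2. *If $n=5$, then $q_k>0$ for all $k\ge2$. If $n\ge7$, then $g_0$ is a saddle of $F$ in its conformal class.*
3. *If $n\ge23$, then $q_5>0$.*

Part 1 proves the second half of [Ok, Conjecture 1.3.13]. Part 3 disproves the first half, which predicts $q_5<0$ and had been checked by computer for $n\le17$.

Theorem 2 uses Okikiolu's Hessian computations, while Theorem 1 does not. We do not decide whether $g_0$ maximizes $F$ among all metrics on $S^3$.

## 2. A determinant formula in dimension three

Fix a closed connected $(M^3,h)$. Integrals and inner products use its volume measure, normalized to mass one.

Put $\omega(t)=t-\log(1+t)$ for $t>-1$. For a self-adjoint Hilbert–Schmidt operator $X$ with $I+X>0$, put $\Omega(X)=\operatorname{Tr}\omega(X)$. This is continuous in the Hilbert–Schmidt norm. For any orthonormal family $(e_i)$,
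$$\Omega(X)\ge\sum_i\omega(\langle e_i,Xe_i\rangle),\qquad \Omega(X)\ge\omega(\|X\|_{HS}).\tag{1}$$
The first bound is Jensen's inequality together with $\omega\ge0$. The second holds because $\omega(t)\ge\omega(|t|)$ and $\omega(t)/t^2$ decreases on $(0,\infty)$.

Let $P>0$ be $\Delta_h$ plus a smooth potential plus a self-adjoint smoothing operator. We use two properties of the Kontsevich–Vishik canonical trace $\operatorname{TR}$, which extends the ordinary trace ([KV]; [Ok, Theorem 1.2.2 and (1.3.8)]):
$$\frac{d}{ds}\log\det P=\operatorname{TR}(\dot PP^{-1}),\qquad \operatorname{TR}(QP^{-1})=\int Q\,m_P.$$
Here $Q$ is a smooth function, and $m_P$ is the regular part of the Green kernel of $P$ on the diagonal.

The following factorization is of a known type; compare [Da, HL].

**Lemma 5.** *If $P$ and $P+B$ are both such operators, then*
$$\log\det(P+B)=\log\det P+\operatorname{TR}(BP^{-1})-\Omega(P^{-1/2}BP^{-1/2}).$$

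*Proof.* The operator $X=P^{-1/2}BP^{-1/2}$ has order $-2$, so it is Hilbert–Schmidt. The resolvent identity gives
$$\frac d{ds}\log\det(P+sB)=\operatorname{TR}(BP^{-1})-\operatorname{Tr}\big(sX^2(I+sX)^{-1}\big).$$
Integrate over $[0,1]$. ∎

If $P$ has no smoothing part and $u>0$ is smooth, then
$$\det(u^{-5}Pu)=\det P.\tag2$$
This is the argument of Parker and Rosenberg [PR]. The operator $u^{-5}Pu$ is similar to $P_1$, where $P_t=u^{-2t}Pu^{-2t}$, and
$$\partial_t\zeta_{P_t}(z)=4z\operatorname{Tr}\big((\log u)P_t^{-z}\big).$$
The last trace vanishes at $z=0$, because the local heat expansion has no constant term in odd dimensions.

For $g=u^4h$, set
$$V=-\frac{\Delta_hu}{u},\qquad H=\Delta_h+V.$$
Then
$$\Delta_g=u^{-5}Hu,\qquad \langle uf,H(uf)\rangle=\int u^2|\nabla f|^2.\tag3$$
In particular $H\ge0$ and $\ker H=\mathbb Ru$.

**Lemma 6.** *Let $P=H+Q>0$ with $Q$ smooth. The operator $P^{-1/2}QP^{-1/2}$ has simple top eigenvalue $\tau_0=1$. If $\tau_j$, $j\ge1$, are its other eigenvalues, then*
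$$\log{\det}'\Delta_g=\log\det P+1-\int Q\,m_P+\log\frac{\int u^6}{\langle u,Pu\rangle}-\sum_{j\ge1}\omega(-\tau_j).\tag4$$

*Proof.* The first claim follows from $P^{-1/2}QP^{-1/2}=I-P^{-1/2}HP^{-1/2}$. For $0<s\le1$, the operator $H+sQ=(1-s)H+sP$ is positive. Lemma 5 gives
$$\log\frac{\det(H+sQ)}s=\log\det P+(1-s)\Big(1-\int Qm_P\Big)-\sum_{j\ge1}\omega(-(1-s)\tau_j).$$
By (2), $\det(H+sQ)=\det(\Delta_g+su^{-4}Q)$. The lowest eigenvalue of the latter operator is $s\langle u,Pu\rangle/\int u^6+O(s^2)$. The determinant of its remaining spectrum tends to $\det'\Delta_g$. Let $s\to0$. ∎

**Proof of Theorem 3.** Let $(\nu_j,e_j)$ be the eigenpairs of $\Delta_h$. For $\lambda>1$,
$$m_{\Delta_h+\lambda}(x)=m_{\Delta_h+1}(x)-\sum_j\frac{(\lambda-1)e_j(x)^2}{(\nu_j+1)(\nu_j+\lambda)}.$$
The sum is continuous in $x$. As $\lambda\to\infty$ it increases to $+\infty$ at every point, because $\delta_x\notin H^{-1}$. By compactness, some $P=\Delta_h+\lambda$ has $m_P=-v^2$ with $v>0$ smooth. For every $u$,
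$$-\int Qm_P=\langle v,(P-H)v\rangle\le\langle v,Pv\rangle.$$
Thus (4) gives $F(u^4h)\le C+\log\big(\|u\|_6^2/\langle u,Pu\rangle\big)$. This is bounded above by the Sobolev inequality. ∎

## 3. The round conformal class

Now let $h=g_0$ on $S^3\subset\mathbb R^4$, so that $L=\Delta+\frac34$. The eigenvalue of $\Delta$ on $\mathcal H_k$ is $\lambda_k=k(k+2)$, with multiplicity $(k+1)^2$.

At distance $\theta$, the Green kernels of $L$ and $\Delta$ are
$$\frac{\pi}{4\sin(\theta/2)}\qquad\text{and}\qquad\frac{(\pi-\theta)\cot\theta}{2}-\frac14 .$$
Their regular parts on the diagonal are $0$ and $-\frac34$; see [Ok, Example 1.2.4]. Put
$$\bar u=\int u,\quad E=\int|\nabla u|^2,\quad N=\int u^2+\tfrac43E,\quad J=\int V=\int|\nabla\log u|^2.$$

### 3.1. Two identities

Let $\Phi(u)$ be the sum in (4) for $P=L$ and $Q=Lu/u$, and let $\delta=\Phi(1)$. Since $\bar R_g=6N/\int u^6$, Lemma 6 gives
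$$\log\frac{\bar R_g\det'\Delta_g}{6\det'\Delta}=\delta-\Phi(u),\qquad F(g)-F(g_0)=\delta-\Phi(u)-\log\frac N{\|u\|_6^2}.\tag5$$

Next, let $K$ be the operator $\Delta^{-1/2}V\Delta^{-1/2}$ on mean-zero functions, where multiplication by $V$ is followed by projection to mean zero. Then $I+K>0$, because $\bar u\neq0$. We claim that
$$\delta-\Phi(u)=\log\frac N{\bar u^2}-\frac34J-\Omega(K).\tag6$$

Let $\Pi$ be the projection onto constants. For $s,\beta>0$, Lemma 5 and (2) give
$$\det(H+s+\beta\Pi)=\det(\Delta_g+su^{-4})\big(1+\beta\langle1,(H+s)^{-1}1\rangle\big).$$
Letting $s\to0$ yields $\det(H+\beta\Pi)=\beta\bar u^2\det'\Delta_g/\int u^6$. Now apply Lemma 5 with $P=\Delta+\beta\Pi$ and $B=V$. Here $\det P=\beta\det'\Delta$ and $m_P=\beta^{-1}-\frac34$. As $\beta\to\infty$, $P^{-1/2}VP^{-1/2}\to0\oplus K$ in Hilbert–Schmidt norm. Together with (5), this proves (6).

For a conformal diffeomorphism $\varphi$ with $\varphi^*g_0=w^4g_0$, write $u_\varphi=w\,(u\circ\varphi)$. Both $\Phi$ and $N$ are invariant under $u\mapsto u_\varphi$, and $\Phi$ is also invariant under scaling.

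**Proposition 7.** *We have $\delta<0.214$. Suppose $\Phi(u)\le0.216$. After replacing $u$ by a positive multiple of some $u_\varphi$,*
$$\Phi(u)-\delta\ge\frac E{50},\qquad \Phi(u)-\delta\ge c\,\|L^{-1/2}VL^{-1/2}\|_{HS}^2,\tag7$$
*where $c>0$ is an absolute constant.*

Thus $\Phi\ge\delta$ always, with equality exactly when some $u_\varphi$ is constant. Theorem 1 follows from (5) and the sharp Sobolev inequality $\|u\|_6^2\le N$ [Au]. The rest of this section proves the proposition.

For $u=1$, the eigenvalues $\tau$ are $3/(4p^2-1)$ with multiplicity $p^2$, for $p\ge1$. Their squares sum to $9\pi^2/64$. For $0\le\tau\le\frac3{35}$,
$$\omega(-\tau)\le\tau^2\Big(\frac12+\frac{\tau}{3(1-\tau)}\Big)\le\frac{17}{32}\tau^2.$$
Hence
$$\delta\le4\Big(\log\frac54-\frac15\Big)+\frac{17}{32}\Big(\frac{9\pi^2}{64}-\frac{29}{25}\Big)<0.0926+0.1211<0.214.$$

### 3.2. An a priori bound

We use Hersch's balancing argument [He], with test functions $x_ju$ as in [FL].

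The signed measure with density $uLu$ has positive total mass. Push it forward by the standard Möbius maps parametrized by the unit ball. Its normalized centre of mass extends continuously to the identity map of the boundary sphere, so it vanishes somewhere. We may therefore assume
$$\int x\,uLu=0.$$
Then the functions $L^{1/2}(x_ju)$ are orthogonal to the top eigenvector $L^{1/2}u$ of $L^{-1/2}QL^{-1/2}$.

By (3), the forms $H$ and $Q$ on the span of the $x_ju$ have matrices
$$D=\int u^2(I-xx^T),\qquad M=\int xx^T\,uLu.$$
Let $\mu_1\ge\dots\ge\mu_4>-1$ be the eigenvalues of $D^{-1/2}MD^{-1/2}$, with orthonormal eigenvectors $\xi_i$. Since $L=H+Q$, (1) gives
$$\Phi(u)\ge\sum_i\chi(\mu_i),\qquad \chi(\mu)=\omega\Big(\frac{-\mu}{1+\mu}\Big)=\log(1+\mu)-\frac\mu{1+\mu}.$$
The numbers $p_i=\int u^2(\xi_i\cdot x)^2/\int u^2$ are nonnegative and sum to one. Therefore
$$\frac{3N}{4\int u^2}=\frac{\operatorname{tr}M}{\int u^2}=\sum_i\mu_i(1-p_i)\le\mu_1+\mu_2+\mu_3.$$

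Suppose $N\ge2\int u^2$, so that $\mu_1+\mu_2+\mu_3\ge\frac32$. If $\mu_1>2$, then $\Phi\ge\chi(2)>0.4$. Otherwise, the formula $\chi'(\mu)=\mu/(1+\mu)^2$ shows that $\chi$ lies above its tangent at $\frac12$ throughout $(-1,2]$. Then
$$\Phi\ge3\chi(\tfrac12)=3\log\tfrac32-1>0.216.$$
Both cases contradict the hypothesis. Hence $N<2\int u^2$. Since $\lambda_1=3$, we also have $N\ge\bar u^2+5(\int u^2-\bar u^2)$. It follows that $\bar u^2>\frac38N$.

Now maximize $\int u_\varphi$ over the conformal group. This is the nearest-optimizer normalization of [BE]. The maximum is attained, because $\int u_\varphi\to0$ as $\varphi$ leaves compact sets. Replacing $u$ by a maximizer preserves the inequality $\bar u^2>\frac38N$. Differentiating along the flow of $\nabla x_j$ gives $\int ux_j=0$. After scaling,
$$u=1+r,\qquad r=\sum_{k\ge2}r_k,\quad r_k\in\mathcal H_k,\qquad N<\tfrac83.$$
Write $a_k=\|r_k\|_2$ and $a=\|r\|_2$. Since $N=1+a^2+\frac43E$ and $E\ge8a^2$,
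$$a^2<\tfrac17,\qquad E<\tfrac54.\tag8$$
If $r=0$ there is nothing to prove, so assume $E>0$.

### 3.3. A Schur complement estimate

Split the mean-zero functions as $\mathcal H_1\oplus\mathcal H_{\ge2}$. Let $K'$ be the compression of $K$ to $\mathcal H_{\ge2}$. Let $Y$ be the Schur complement of $I+K'$ in $I+K$, written in the orthonormal basis $(2x_j)$ of $\mathcal H_1$.

The $\mathcal H_1$ block of $K$ has trace $\frac43J$. The block determinant formula, applied to finite truncations and passed to the limit, gives
$$\Omega(K)=\tfrac43J-\log\det Y+\Omega(K').$$
Since $Hu=0$, we have $\langle r,Hr\rangle=\langle1,H1\rangle=J$. Applying (1) to the unit vector $\Delta^{1/2}r/\sqrt E$ gives $\Omega(K')\ge\omega(J/E-1)$. Thus (6) implies
$$\delta-\Phi\le\log N-\tfrac{25}{12}J-\omega(J/E-1)+\log\det Y.\tag9$$

To estimate $Y$, put
$$B=4\int u\,xx^T=I+b.$$
The matrix $b$ is symmetric and trace-free. Let $|b|$ and $\|b\|$ be its Hilbert–Schmidt and operator norms. The formula
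$$\int x_ix_jx_kx_l=\tfrac1{24}(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})$$
shows that $r_2=3x^Tbx$. Using $\operatorname{tr}b=0$, we obtain
$$\|b\|^2\le\tfrac34|b|^2=a_2^2<\tfrac17,\qquad\text{so}\qquad\|b\|<\tfrac25.\tag{10}$$

Consider the mean-zero test functions
$$f_j=\tfrac12\big(x_j+u\,(Bx)_j\big),\qquad S=\sum_{j=1}^4\langle f_j,Hf_j\rangle.$$
The $\mathcal H_1$ component of $f_j$ is $(\Theta x)_j$, where $\Theta=\frac12(I+B^2)=I+b+\frac12b^2$. A Schur complement is the minimum of the quadratic form over the other component. Hence, as matrices,
$$\big(\langle f_i,Hf_j\rangle\big)_{ij}\ge\tfrac34\Theta Y\Theta.$$
The arithmetic–geometric mean inequality now gives
$$\log\det Y\le4\log\frac S3-2\log\det\Theta\le\frac{4S-12}3-2\log\det\Theta.\tag{11}$$

We compute the three parts of $S$. First,
$$\sum_j\langle x_j,Hx_j\rangle=3+J.$$
Next, $H(uf)=u\Delta f-2\nabla u\cdot\nabla f$. Also $x^Tbx\in\mathcal H_2$ and $\int u\,x^Tbx=\frac14|b|^2$. Therefore
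$$\sum_j\langle x_j,H(u(Bx)_j)\rangle=3\int u\,x^TBx-\int\nabla u\cdot\nabla(x^TBx)=3-\tfrac54|b|^2.$$
Finally, put
$$\gamma=\sum_j|\nabla(Bx)_j|^2=\operatorname{tr}B^2-|Bx|^2\le3+|b|^2+2\|b\|.$$
By (3), the last part is $\int u^2\gamma$. Since $\int(1+2r)xx^T=\frac14(I+2b)$,
$$\int u^2\gamma=3-\tfrac14|b|^2-\tfrac12\operatorname{tr}b^3+\int r^2\gamma.$$
Adding these parts, with the cross term counted twice, gives
$$4S-12=J-\tfrac{11}4|b|^2-\tfrac12\operatorname{tr}b^3+\int r^2\gamma.$$

Differentiation shows that $\log(1+t+t^2/2)\ge t-\frac16\max(t,0)^3$ for all real $t$. Apply this to the eigenvalues $b_i$ of $b$. Then (11), (8) and (10) give
$$\begin{aligned}
\log\det Y&\le\tfrac13J-\tfrac{11}{12}|b|^2+\tfrac16\sum_i|b_i|^3+a^2\big(1+\tfrac13|b|^2+\tfrac23\|b\|\big)\\
&\le\tfrac13J+\tfrac{19}{15}a^2-\big(\tfrac{11}{12}-\tfrac1{15}-\tfrac1{21}\big)|b|^2\\
&\le\tfrac13J+\tfrac43a^2-a_2^2.
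\end{aligned}$$

### 3.4. Conclusion

Minimizing over $J>0$ shows that $\frac74J+\omega(J/E-1)\ge\log(1+\frac74E)$. Hence (9) yields
$$\Phi-\delta\ge\log\frac{1+\frac74E}{1+a^2+\frac43E}-\tfrac43a^2+a_2^2.$$
Use $\log t\ge1-1/t$, together with $\frac5{12}E\ge a^2$ and $1+\frac74E<\frac{16}5$. This gives
$$\Phi-\delta\ge\tfrac5{16}\big(\tfrac5{12}E-a^2\big)-\tfrac43a^2+a_2^2
=\tfrac{19}{48}a_2^2+\sum_{k\ge3}\Big(\frac{25\lambda_k}{192}-\frac{79}{48}\Big)a_k^2.$$
We have $\lambda_2=8$, $\lambda_k\ge15$ for $k\ge3$, and $\frac{25}{192}-\frac{79}{720}=\frac{59}{2880}>\frac1{50}$. The right side is therefore at least $E/50$, which is the first inequality in (7).

For the second, (6) now gives
$$\tfrac34J+\Omega(K)=\log N+\Phi-\delta\le C(\Phi-\delta).$$
Since $\Phi-\delta$ is bounded, (1) gives $\|K\|_{HS}^2\le C(\Phi-\delta)$. Split $L^{-1/2}VL^{-1/2}$ into blocks according to constants and mean-zero functions.

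- The constant block is $\frac43J$.
- The mean-zero block has Hilbert–Schmidt norm at most $\|K\|_{HS}$.
- The off-diagonal blocks have norm at most $C\|\Delta^{-1/2}(V-J)\|_2$. Since $Hr=-V$, this equals $C\|(I+K)\Delta^{1/2}r\|_2\le C'\sqrt E$.

This proves Proposition 7 and Theorem 1. ∎

## 4. Nearby conformal classes

The difficulty in Theorem 2 is that the conformal group is noncompact, so $u$ may concentrate. We therefore take Taylor expansions in conformally invariant norms.

For a trace-free symmetric endomorphism field $A$, put $h_A=g_0(e^A\cdot,\cdot)$. This metric has the same volume form as $g_0$. Write $L_A=L_{h_A}$, $m_A=m_{L_A}$ and $\Lambda(g)=\log\det L_g$. By (2), $\Lambda$ is conformally invariant. Call $A$ *TT* if it is also divergence-free.

### 4.1. Preliminaries

**A slice.** Given a $C^\infty$ neighbourhood of $0$, every $h$ close enough to $g_0$ is, up to diffeomorphism, conformal to $h_A$ for a TT field $A$ in that neighbourhood. This is standard (compare [FM]), and we recall the proof.

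Let $A(h)$ be the trace-free part of $\log(g_0^{-1}h)$, and put $\psi_X(x)=\exp_xX(x)$ for a vector field $X$. The map
$$(X,h)\mapsto\operatorname{div}A(\psi_X^*h)$$
is $C^1$ from $C^{l+1,\alpha}\times C^{l+3}$ to $C^{l-1,\alpha}$, and its values are orthogonal to the conformal Killing fields. Its $X$-derivative at $(0,g_0)$ is elliptic and self-adjoint, with kernel exactly those fields. The implicit function theorem gives a small zero $X$, which is smooth by elliptic regularity. Since $l$ is arbitrary, the claim follows.

**The Hessians.** We use the following results from [Ok, Theorem 1.3.3, §4, (5.2.1) and Lemmas 5.1.1, 5.2.1, 5.3.1].

- The metric $g_0$ is critical for $F$ and $\Lambda$.
- TT tensors and multiples $\psi g_0$ are orthogonal for $\operatorname{Hess}F$.
- On TT tensors, $-\operatorname{Hess}F$ and $-\operatorname{Hess}\Lambda$ are positive definite. Each is the form of a pseudodifferential operator of order three with positive principal symbol.

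By Gårding's inequality and Rellich's theorem, both forms are equivalent to $\|A\|^2_{H^{3/2}}$ on TT tensors. Indeed, a null space in the completion would be finite-dimensional and rotation-invariant, hence would consist of smooth tensors.

Both Hessians vanish in diffeomorphism directions. In conformal directions, $\operatorname{Hess}\Lambda=0$, while $\operatorname{Hess}F\le0$ by Theorem 1. Hence there is $c>0$ such that
$$\operatorname{Hess}F(X)\le c\operatorname{Hess}\Lambda(X)\ \text{ for all }X,\qquad \operatorname{Hess}\Lambda(A)\le-c\|A\|_2^2\ \text{ for TT }A.\tag{12}$$

**Derivative bounds.** Put $T_Q=L^{-1/2}QL^{-1/2}$, and let $\mathcal T$ be the Hilbert–Schmidt closure of $\{T_Q:Q\text{ smooth}\}$. Define
$$G_A=L^{-1/2}L_AL^{-1/2},\qquad \ell_A(T_Q)=\int Qm_A=\langle T_QL^{1/2}1,L^{1/2}m_A\rangle.$$
The pair $d_A=(G_A,\ell_A)$ lies in the Banach space $\mathcal B_{sa}(L^2)\times\mathcal T^*$, and $d_0=(I,0)$. There are $k$ and $C$ such that, for $A$ in a $C^\infty$ neighbourhood of zero,
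$$|\partial_s^i\Lambda(h_{sA})|+\|\partial_s^id_{sA}\|\le C\varepsilon^i,\qquad \varepsilon:=\|A\|_{C^k},\tag{13}$$
for $0\le s\le1$ and $1\le i\le3$.

For $G_A$ this is immediate. The derivatives of $\Lambda(h_A)$ and $m_A$ are canonical traces and canonical kernel densities of products of $L_A^{-1}$ with derivatives of $L_A$. Inversion, composition and the canonical density are continuous in the Fréchet topology of odd-class operators. The $i$-th directional derivative is therefore jointly continuous in the base point and the direction, and it is homogeneous of degree $i$ in the direction. Boundedness near $(0,0)$ and homogeneity give (13).

**Covariance.** If $\varphi^*g_0=w^4g_0$, put $A^\varphi=\varphi^*A$, as an endomorphism field, and $Q^\varphi=w^4(Q\circ\varphi)$. Then $\varphi^*(u^4h_A)=u_\varphi^4h_{A^\varphi}$. The map $U:L^{1/2}f\mapsto L^{1/2}f_\varphi$ is unitary, and
$$G_{A^\varphi}=UG_AU^{-1},\qquad T_{Q^\varphi}=UT_QU^{-1}.$$
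By (2), $\det(L_{A^\varphi}+tQ^\varphi)=\det(L_A+tQ)$ for small $t$. Thus
$$\Lambda(h_{A^\varphi})=\Lambda(h_A),\qquad \ell_{A^\varphi}(T_{Q^\varphi})=\ell_A(T_Q).$$
Consequently, *(13) holds for every $A^\varphi$, with the same $C$ and the same $\varepsilon$.*

**An analytic extension.** For $(G,\ell,T)$ near $(I,0,T_{3/4})$, let $\tau_0$ be the top eigenvalue of $G^{-1/2}TG^{-1/2}$. Let $\tau_j$ be the other eigenvalues, and choose $\xi\neq0$ with $T\xi=\tau_0G\xi$. Set
$$\Psi(G,\ell,T)=-\frac{\ell(T)}{\tau_0}+\log\frac{\|L^{-1/2}\xi\|_6^2}{\langle\xi,G\xi\rangle}-\sum_{j\ge1}\omega(-\tau_j/\tau_0).$$
This function is real-analytic, for three reasons.

- The eigenvalue $\tau_0$ is simple and isolated.
- The function $\|L^{-1/2}\xi\|_6^6$ is a continuous polynomial on $L^2$.
- The last sum equals $\sum_{p\ge2}\operatorname{Tr}(X^p)/p$, where $X$ is Hilbert–Schmidt, depends analytically on the data, and has operator norm below $\frac12$.

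In particular, $\Psi$ has bounded derivatives through order three on a fixed ball.

If $(d_A,T_Q)$ lies in this ball, the operator $L_A-Q/\tau_0\ge0$ has a smooth positive null vector $v$. By (4),
$$F(v^4h_A)=\Lambda(h_A)+\Psi(d_A,T_Q)+1-\tfrac23\log(2\pi^2).\tag{14}$$

### 4.2. Proof of Theorem 2

By the slice and Theorem 1, it suffices to prove the following: if $A$ is TT and sufficiently small in $C^\infty$, and $F(u^4h_A)\ge F(g_0)$ for some $u>0$, then $A=0$. All constants below are independent of $u$ and $A$.

**Step 1: localization.** Put $Q=L_Au/u$, and let $\tau_j$ be as in Lemma 6 with $P=L_A$. Set
$$\Phi_A=\sum_{j\ge1}\omega(-\tau_j),\qquad \rho^2=\sum_{j\ge1}\tau_j^2.$$
Since $G_A=I+O(\varepsilon)$, we have $\|T_Q\|_{HS}\le2(1+\rho)$. Formulas (1), (4), (13) and the sharp Sobolev inequality give
$$\omega(\rho)\le\Phi_A\le\delta+C\varepsilon(1+\rho).$$
The function $\omega$ grows linearly, so $\rho\le C$ for small $\varepsilon$. Hence $\Phi_A\le\delta+C\varepsilon$. In particular $\tau_j\le0.6$ for $j\ge1$, since $\omega(-0.6)>0.3$.

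Apply min–max separately to the positive and negative spectra. It shows that the eigenvalues of $T_Q$ are $\sigma_j=(1+O(\varepsilon))\tau_j$, uniformly in $j$. Let $\tilde u>0$ span the kernel of $L-Q/\sigma_0\ge0$. Since $t\omega'(t)=t^2/(1+t)$,
$$\Phi(\tilde u)=\sum_{j\ge1}\omega(-\sigma_j/\sigma_0)\le\Phi_A+C\varepsilon\rho^2\le\delta+C\varepsilon.$$
For small $\varepsilon$, Proposition 7 applies to $\tilde u$. It provides $\varphi$ such that $W=Q^\varphi/\sigma_0-\frac34$ and $\eta=\|T_W\|_{HS}$ satisfy
$$c\eta^2\le\Phi(\tilde u)-\delta\le C\varepsilon.\tag{15}$$

**Step 2: expansion.** For small $\varepsilon$, the function
$$f(s,t)=\Lambda(h_{sA^\varphi})+\Psi(d_{sA^\varphi},T_{3/4}+tT_W)$$
is defined on $[0,1]^2$. It satisfies
$$|\partial_s^i\partial_t^jf|\le C\varepsilon^i\eta^j\qquad(1\le i+j\le3).$$
By (14), it equals $F(g_{s,t})$ up to a constant, for a smooth family of metrics $g_{s,t}$ conformal to $h_{sA^\varphi}$. Up to scaling,
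$$g_{0,0}=g_0,\qquad g_{0,1}=\varphi^*(\tilde u^4g_0),\qquad g_{1,1}=\varphi^*(u^4h_A).$$

Since $g_0$ is critical, $\nabla f(0,0)=0$. Thus $|\partial_sf|\le C(\varepsilon^2+\varepsilon\eta)$. By (5) and (15), $f(0,1)-f(0,0)\le-c\eta^2$. Therefore
$$0\le f(1,1)-f(0,0)\le-c\eta^2+C(\varepsilon^2+\varepsilon\eta),$$
which gives $\eta\le C\varepsilon$.

The curve $g_{t,t}$ has initial velocity $X=A^\varphi+\psi g_0$ for some function $\psi$. Conformal invariance gives $\operatorname{Hess}\Lambda(X)=\operatorname{Hess}\Lambda(A)$. Taylor's formula and (12) now yield
$$0\le f(1,1)-f(0,0)\le\tfrac12\operatorname{Hess}F(X)+C\varepsilon^3\le-c\|A\|_2^2+C\varepsilon^3.$$
By Sobolev embedding and interpolation,
$$\varepsilon^3\le C\|A\|_{H^{k+2}}^3\le C\|A\|_2^2\,\|A\|_{H^{3k+6}}.$$
Hence $A=0$ once $\|A\|_{H^{3k+6}}$ is small. ∎

## 5. Higher odd dimensions

We prove Theorem 4. Put $\lambda_k=k(k+n-1)$ and
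$$I_n=\int_0^\pi\sin^{n-1}\theta\,d\theta=\frac{\sqrt\pi\,\Gamma(n/2)}{\Gamma((n+1)/2)}.$$
Let $C_k(\theta)$ be the zonal harmonic with $C_k(0)=1$. For a radial function $f$, let $[f]_k$ be the Hadamard finite part of $I_n^{-1}\int_0^\pi fC_k\sin^{n-1}\theta\,d\theta$.

Let $G$ be the Green kernel of $\Delta$, with additive constant chosen so that its regular part vanishes on the diagonal. Okikiolu's formula [Ok, (1.3.12) and Theorem 1.2.6] states that, for $k\ge1$,
$$q_k=\frac{n^2-4}2-\frac{(n-2)^2}4\lambda_k^2\,[G^2]_k.$$
Also $q_1=0$, because $\mathcal H_1$ corresponds to conformal diffeomorphisms.

### 5.1. A recurrence

Near zero, $G=\theta^{2-n}G_1+\theta^2G_2$, where $G_1,G_2$ are smooth and even and $G_1(0)=I_n/(n-2)$. The boundary terms in the integrations by parts below are therefore sums of odd powers of the cutoff and terms tending to zero. They have no finite part.

For $\theta>0$ we have $G''+(n-1)\cot\theta\,G'=1$. Thus $e=(G')^2$ satisfies
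$$\Delta(G^2)=-2G-2e,\qquad \sin\theta\,e'+2(n-1)\cos\theta\,e=2\sin\theta\,G'.\tag{16}$$
Put $e_k=[e]_k$. Since $[G]_k=1/\lambda_k$ for $k\ge1$, the first equation gives
$$y_k:=\frac{q_k}{4(n-1)(n-2)}=\frac{2n+(n-2)\lambda_ke_k}{8(n-1)}.$$
Pair the second equation in (16) with $C_k$, and use the Gegenbauer identities
$$(2k+n-1)\cos\theta\,C_k=(k+n-1)C_{k+1}+kC_{k-1},$$
$$(2k+n-1)\sin\theta\,C_k'=\lambda_k(C_{k+1}-C_{k-1}).$$
For $k\ge2$, this gives
$$(k+n-1)(n-2-k)e_{k+1}+k(k+2n-3)e_{k-1}=-\frac{2(n-2)(2k+n-1)}{(k+1)(k+n-2)}.$$
In terms of $y_k$, it reads
$$\alpha_ky_{k+1}+\beta_ky_{k-1}=2k+n-1,\tag{17}$$
where
$$\alpha_k=\frac{(n-2-k)(k-1)(k+n-2)}k,\qquad \beta_k=\frac{(k+2n-3)(k+1)(k+n)}{k+n-1}.$$
These coefficients satisfy
$$\alpha_k+\beta_k=(2k+n-1)\big(n-(n-2)^2/\lambda_k\big).\tag{18}$$

Starting from $y_1=0$, the cases $k=2,4$ of (17) give
$$y_3=\frac{2(n+3)}{n(n-4)}>0,\qquad y_5=\frac{4(n^3-17n^2-118n-40)}{3n(n-4)(n-6)(n+2)}.$$
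The cubic equals $420$ at $n=23$ and increases thereafter. This proves part 3.

### 5.2. High degrees

The $e_k$ are the eigenvalues of a rotation-invariant pseudodifferential operator whose kernel has leading singularity $I_n^2\theta^{2-2n}$. Its principal symbol, computed from the Fourier transform of $|x|^{2-2n}$ [Ok, (4.1.5)], gives
$$e_k\sim(-1)^{(n-1)/2}\frac{\pi I_n}{2\Gamma(n-1)}\Big(\frac k2\Big)^{n-2}.$$
For $k\ge n-2$, define
$$z_k=(-1)^{(n-1)/2}\,\frac{\pi I_n(n-2)\lambda_k}{16\,(n-1)!}\cdot\frac{\Gamma(\frac{k+1}2)}{\Gamma(\frac{k-n+3}2)}\cdot\frac{\Gamma(\frac k2+n-1)}{\Gamma(\frac{k+n}2)}.$$
Then $y_k/z_k\to1$. Moreover, $z$ solves the homogeneous form of (17) for $k\ge n-1$, where $\alpha_k<0<\beta_k$.

For a constant $\kappa$, put $w_k=y_k-z_k-\kappa$. For $k\ge n-1$, the difference
$$\frac{w_{k-1}}{|z_{k-1}|}-\frac{w_{k+1}}{|z_{k+1}|}$$
has the sign of $2k+n-1-\kappa(\alpha_k+\beta_k)$. This is positive for $\kappa=0$, and by (18) it is nonpositive for $\kappa=1/(n-1)$. Since $w_k/|z_k|\to0$,
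$$0\le y_k-z_k\le\frac1{n-1}\qquad(k\ge n-2).\tag{19}$$

For $n=5$, (19) gives $y_k>0$ for $k\ge3$. The case $k=3$ of (17) gives $y_2=\frac7{32}$. This proves parts 1 and 2 for $n=5$.

Now let $n\ge7$. Log-convexity of $\Gamma$ shows that $|z_k|$ increases with $k$, and that
$$|z_{n-2}|=\frac{\pi(n-2)^2(2n-3)}{8(n-1)^2}\cdot\frac{\Gamma(\frac n2)\Gamma(\frac{3n}2-2)}{\Gamma(n-1)^2}\ge\frac{275\pi}{288}>2.$$
With (19), this proves part 1.

Since $y_3>0$, part 2 requires only one negative $y_k$. If $n\equiv3\pmod4$, then $y_{n-2}<0$. If $n\equiv1\pmod4$ and $n\ge9$, then $y_{n-2}>2$. The case $k=n-3$ of (17) then gives
$$\beta_{n-3}\,y_{n-4}<3n-7-\frac{2(n-4)(2n-5)}{n-3}=-\frac{n^2-10n+19}{n-3}<0.$$
This completes the proof. ∎
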